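# A temperature-dependent prefactor in the tail of the order-parameter distribution of the two-dimensional Ising model: A rigorous study of the critical window

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the tail of the order-parameter probability density function (PDF) of the square Ising model on an $L\times L$ torus at inverse temperature $\beta_c+t/L$, for every real $t$. In the variable $x=M/L^{15/8}$, the tail is $p_\infty(t)\,x^{7-32t^2/\pi}\exp(-a_\infty x^{16}+b_\infty tx^8)$ with $a_\infty,b_\infty>0$. The exponent of the prefactor therefore varies continuously across the critical window, and it takes the conjectured value $(\delta-1)/2=7$ only at $t=0$. The amplitude $p_\infty(t)$ is expressed through the Ferdinand–Fisher function, which extends Bruce's relation for the Privman–Fisher coefficient to the whole window. These results follow from a formula with relative error $O(x^{-16})$ that holds throughout the scaling region outside the coexistence curve.

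## I. Introduction

The distribution of the order parameter is a standard finite-size signature of a universality class [1]. For the square Ising model on an $L\times L$ torus, the natural variable is $x=M/L^{15/8}$, where $M$ is the total magnetization. At the critical point, its limiting PDF was conjectured [2–4] to have the tail

$$p(x)\simeq p_\infty x^{\psi}\exp(-a_\infty x^{\delta+1}),\qquad \psi=\frac{\delta-1}{2},\qquad \delta=15. \tag{1}$$

Bruce [2] also tied the two constants to the Privman–Fisher coefficient $U_o$, the size-independent term of the critical free energy:

$$U_o=\frac12\ln\frac{2\pi p_\infty^2}{a_\infty\delta(\delta+1)}. \tag{2}$$

Malakis and Fytas [5] tested both statements by entropic sampling for $L\le140$. They found a fitting window consistent with $\psi=7$ and recovered Eq. (2) to about 7%. Recent simulations reach much further into the tail [6,7], and Ref. [6] reports the fitted value $\psi=6.640(15)$. Scaling and renormalization-group arguments for Eq. (1) are given in Refs. [8,9].

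On the rigorous side, Camia, Garban and Newman [10] proved the leading behavior $\exp(-cx^{16})$ in a square. Camia, El Dakkak and Peccati [11] related the prefactor to the influence of the boundary conditions. The closest work to ours is that of Liu *et al.* [12]. They obtain the full tail of the magnetization observed in a bounded window of the critical plane, with a prefactor exponent that depends on the shape of the window. These results concern $\beta=\beta_c$, where the limiting field is scale covariant.

Finite-size scaling, however, involves a whole family of distributions, one for each value of $t=(\beta-\beta_c)L$. We prove that their tails are

$$p_t(x)\simeq p_\infty(t)\,x^{7-32t^2/\pi}\exp(-a_\infty x^{16}+b_\infty t x^8), \tag{3}$$

and we determine how $p_\infty(t)$ depends on $t$. We know of no earlier statement of this law. The new exponent comes from the logarithmic specific heat. In the unconstrained system the logarithm is cut off at the length $L$. In a system constrained to have a large $x$ it is cut off at a length of order $Lx^{-8}$. The difference changes the free energy by $(4/\pi)t^2\ln x^8$.

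The proof uses several earlier ideas:

- A scaling form with a logarithmic term is a standard hypothesis of Ising field theory [13]. We prove the version that we need.
- Exponential decay and mixing in a field at $\beta_c$ are established in Refs. [14–16]. Our argument for the whole window borrows from Ref. [15] the idea that a long source path is unlikely to avoid the ghost vertex.
- Bounding energy correlations by mixing rates follows Duminil-Copin and Manolescu [17].
- The last step is exponential tilting followed by Fourier inversion, as in Ref. [12].

Section II controls the free energy in a field, first its dependence on the lattice size and then its dependence on temperature. Section III derives the tail and discusses the Privman–Fisher coefficient. Section IV contains our conclusions.

## II. The free energy in a field near the critical point

### A. Notation and known results

For an edge $e=uv$, put $E_e=\sigma_u\sigma_v$. On the torus, define

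$$Z_L(\beta,H)=\sum_\sigma\exp\Big(\beta\sum_eE_e+HM\Big),\qquad f=\lim_{L\to\infty}L^{-2}\ln Z_L,$$

and let $m=\partial_Hf$ and $\chi=\partial_H^2f$. Write $\tau=\beta-\beta_c$ and $\Lambda_n=\{-n,\dots,n\}^2$, and let $M_B$ be the magnetization of a set $B$. We fix an arbitrary $A\ge1$ and assume

$$0<H\le1,\qquad \xi=H^{-8/15},\qquad |\tau|\le\min(1/4,\,A/\xi). \tag{4}$$

The positive constants $c,C$ may depend on $A$, but not on $H$, $\tau$ or $L$.

We use the Griffiths, Ginibre, FKG and GHS inequalities and the Lee–Yang theorem. We also use the Fortuin–Kasteleyn (FK) representation, in which a field is represented by *field edges* joining each site to a ghost vertex $g$ [18]. The FK configuration of lattice edges is denoted by $\omega$, and FK measures by $\phi$. Four further published results are needed, all in zero field.

**(I1) Estimates below the correlation length.** Let $n$ be at most a fixed multiple of $\xi$. The following hold uniformly in FK boundary conditions imposed at a distance of order $n$.

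- A rectangle of fixed shape and size $n$ has an open crossing, and also a dual crossing, each with probability at least $c$.
- The origin is connected to distance $n$ with probability of order $n^{-1/8}$. Also $\langle\sigma_0\rangle^+_{\Lambda_n}\le Cn^{-1/8}$.
- Changing the boundary conditions changes the probability that an edge at the origin is open by at most $C/n$.

At $\beta_c$ these follow from Refs. [19,20]. They persist up to the characteristic length by Sec. 2 and Theorems 1.4 and 1.6 of Ref. [17], and that length is at least $c/|\tau|$ [21]. Gluing and monotonicity extend them to any fixed multiple of it.

**(I2) Bulk thermodynamics** [22]. For some constants $f_c$ and $f_2$,

$$f(\beta,0)=f_c+\sqrt2\,\tau-\frac4\pi\tau^2\ln|\tau|+f_2\tau^2+o(\tau^2). \tag{5}$$

The spontaneous magnetization is asymptotic to $(8\sqrt2\,\tau)^{1/8}$ as $\tau\downarrow0$. The susceptibility of the plus state is $O(|\tau|^{-7/4})$ on both sides of $\beta_c$.

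**(I3) The Ferdinand–Fisher function** [23]. Put $U_L(\beta)=\ln Z_L(\beta,0)-L^2f(\beta,0)$. Then $U_L(\beta_c+t/L)\to U(t)$, where

$$2e^{U(t)}=e^{c_+}\sum_{\pm}\prod_{n\in\mathbb Z+1/2}(1\pm e^{-\lambda_n})+e^{c_-}\Big[\prod_{n\in\mathbb Z}(1+e^{-\lambda_n})+\operatorname{sgn}(t)\prod_{n\in\mathbb Z}(1-e^{-\lambda_n})\Big]. \tag{6}$$

Here $\lambda_s=(16t^2+4\pi^2s^2)^{1/2}$ and $c_\pm=\int_{\mathbb R}\ln(1\pm e^{-\lambda_s})\,ds$. In particular, $U(0)=\ln(2^{1/4}+2^{-1/2})=-U_o$.

**(I4) The massive scaling limit** [24]. Let $\tau\to0$ from either side. Measure spins in units of $|\tau|^{1/8}$ and lengths in units of the correlation length, which is asymptotic to a constant times $1/|\tau|$. Then every even spin correlation of the infinite-volume plus state converges, for almost every configuration of points.

We also use the Landau–Kolmogorov inequality for supremum norms on a fixed interval:

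$$\|u^{(j)}\|\le C_j\Big(\|u\|+\|u\|^{1/(j+1)}\|u^{(j+1)}\|^{j/(j+1)}\Big). \tag{7}$$

### B. Local estimates

**Lemma 1.** *Let $n$ be at most a fixed multiple of $\xi$, and give $\Lambda_n$ arbitrary boundary spins.*

*(a) For any site-dependent field with values in $[0,2H]$ and any $B\subset\Lambda_n$, we have $\langle M_B^2\rangle\le Cn^{15/4}$.*

*(b) In the field $H$, changing the boundary spins changes the law of the spins in $\Lambda_r$ by at most $C(r/n)^\theta$ in total variation, for some $0<\theta\le1/2$.*

*(c) There is a number $\bar E=\bar E(\beta)$ such that, in the field $H$, an edge $e$ at the origin satisfies $|\langle E_e\rangle-\bar E|\le C/n$.*

*Proof.* (a) Start with zero field and plus boundary spins. Enclose two sites in disjoint plus boxes, apply (I1), and sum over the sites. This gives $\langle M^2\rangle^+\le Cn^{15/4}$. The GHS inequality then yields

$$\langle\exp(\lambda n^{-15/8}M)\rangle^+\le e^{C(\lambda+\lambda^2)},\qquad\lambda\ge0. \tag{8}$$

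All moments of $M$ are nonnegative here. Hence $\langle e^{2HM}\rangle^+\ge1$, and Eq. (8) gives $\langle M^2e^{2HM}\rangle^+\le Cn^{15/4}$. This settles plus boundary spins with the uniform field $2H$. By Ginibre's inequality, that case dominates all the others.

(b) Each dyadic annulus contains a circuit of plus spins with probability at least $c$, whatever the spins outside it. By monotonicity it suffices to check this in zero field with minus boundary spins. There, (I1) provides an open FK circuit between two dual circuits, and its sign is plus with probability $1/2$.

A plus circuit therefore surrounds $\Lambda_r$ except with probability $C(r/n)^\theta$. Couple the measure monotonically with the plus-boundary measure, revealing spins from the outside. Inside the first plus circuit of the lower configuration, the two configurations can be taken equal.

(c) Consider zero field first. Wire the plus boundary spins together, wire the minus boundary spins together, and call the resulting FK measure $\phi$. The Ising measure is coupled to $\phi(\cdot\mid\mathcal N)$, where $\mathcal N$ is the event that the two classes are not connected. In this coupling, $\langle E_e\rangle$ is a fixed affine function of the probability that $e$ is open.

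Let $X$ be $\omega_e$ minus its infinite-volume mean. By (I1), $|\phi^\zeta(X)|\le C/n$ for every FK boundary condition $\zeta$ on $\Lambda_{n/2}$.

Let $\mathcal N_0\supset\mathcal N$ be the event that the two classes are not connected by edges outside $\Lambda_{n/2}$. An exterior configuration in $\mathcal N_0$ induces a boundary condition $\zeta$. Let $\zeta'$ be obtained from $\zeta$ by merging the two classes. The density of $\phi^{\zeta'}$ with respect to $\phi^\zeta$ is proportional to $1-\frac12\mathbf 1_{\mathcal N}$, so

$$\phi^\zeta(X\mathbf 1_{\mathcal N})=2\phi^\zeta(X)-2\phi^\zeta\big(1-\tfrac12\mathbf 1_{\mathcal N}\big)\,\phi^{\zeta'}(X)=O(1/n).$$

Thus $|\phi(X\mathbf 1_{\mathcal N})|\le C\phi(\mathcal N_0)/n$. If $\mathcal N_0$ occurs and there is a dual circuit in $\Lambda_n\setminus\Lambda_{n/2}$, then $\mathcal N$ occurs. Both events are decreasing, so FKG and (I1) give $\phi(\mathcal N)\ge c\,\phi(\mathcal N_0)$. This proves (c) in zero field.

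Now put $n_i=\lfloor2^{-i}n\rfloor$ and switch on the field in the shells $\Lambda_{n_i}\setminus\Lambda_{n_{i+1}}$, outermost first. While shell $i$ is being switched on, the field in $\Lambda_{n_{i+1}}$ vanishes. The conditional mean of $E_e-\bar E$, given the spins outside that box, is therefore $O(1/n_i)$. By (a), the covariance of $E_e$ with the magnetization of the shell is $O(n_i^{7/8})$. The last box, of bounded size, contributes $O(H)$. The total change in $\langle E_e\rangle$ is at most $CHn^{7/8}\le C/n$. ∎

**Lemma 2.** *Fix the following arrangement: a box $B$; a rectangle $S$ in its interior; two squares $V_1,V_2$ in the interior of $S$; and finitely many further rectangles in the interior of $B$, disjoint from $S$. Dilate it by $r$, where $r$ exceeds a constant $r_0$ and is at most a fixed multiple of $\xi$.*

*In any uniform field $s\in[0,H]$, given all lattice and field edges not belonging to $B$, the following events occur together with probability at least $c$:*

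*(i) one open cluster of $\omega|_S$ has at least $cr^{15/8}$ sites in each of $V_1$ and $V_2$;*

*(ii) each of the further rectangles has a dual crossing in its long direction;*

*(iii) no cluster of $\omega|_B$ has more than $Cr^{15/8}$ sites.*

*Proof.* Summing over the field edges of $B$ reweights the zero-field law of $\omega|_B$, with the induced boundary condition, by

$$e^{s|\mathcal C_g|}\prod_{\mathcal C\ne\mathcal C_g}\cosh(s|\mathcal C|).$$

Here the clusters include the boundary wirings, and $\mathcal C_g$ is the cluster wired to the ghost. This weight is at least $1$. Its mean is at most $C$, by Griffiths' inequality and Eq. (8). It therefore suffices to treat $s=0$.

Count the sites of $V_1$ that are connected to the boundary of a slightly larger concentric square. By (I1), this number has mean at least $cr^{15/8}$ and second moment at most $Cr^{15/4}$. So it exceeds $cr^{15/8}$ with probability at least $c$. The same holds for $V_2$. Open circuits between the concentric squares, together with an open path joining the two circuits, then give (i) by FKG.

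Given the edges of $S$, event (ii) has probability at least $c$ by (I1) and FKG. Finally, the sum of the squared cluster sizes in $B$ has mean at most $Cr^{15/4}$, by Lemma 1(a). A large constant in (iii) thus makes its failure probability smaller than half the probability of (i) and (ii). ∎

### C. Exponentially small finite-size corrections

**Proposition 1.** *For $R\ge\xi$ and all $H'\ge H$,*

$$0\le\langle\sigma_0\rangle^+_{\Lambda_R,H'}-\langle\sigma_0\rangle^{\rm free}_{\Lambda_R,H'}\le C\xi^{-1/8}e^{-cR/\xi}. \tag{9}$$

*For $L\ge8\xi$ and all $H'\ge H$,*

$$|\ln Z_L(\beta,H')-L^2f(\beta,H')|\le Ce^{-cL/\xi}. \tag{10}$$

*Proof. Step 1: a path expansion.* The lower bound in Eq. (9) is Griffiths' inequality. For the upper bound we use the backbone of the high-temperature expansion [25]. Field edges have weight $\tanh H'$ and lattice edges have weight $\tanh\beta$. Plus boundary conditions add *boundary edges*: the lattice edges leaving $\Lambda_R$, with their outer ends identified with $g$.

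Let $\mathcal Z(G)$ be the generating function of the even subgraphs of a graph $G$, and put $Q_G(F)=\mathcal Z(G\setminus F)/\mathcal Z(G)$. This ratio decreases when $F$ grows. It also decreases when edges are added to $G$, by Griffiths' inequality applied to

$$1/Q_G(F)=\Big\langle\prod_{e\in F}\big(1+{\rm wt}(e)E_e\big)\Big\rangle_{G\setminus F}.$$

Given a subgraph whose odd vertices are $0$ and $g$, walk from $0$ as follows. At each site, inspect the field edge first. Then inspect the lattice and boundary edges clockwise, starting from the edge of arrival (or from a fixed direction at the first step). Skip edges already inspected, and leave by the first occupied edge. By parity, the walk $\gamma$ continues until it reaches $g$, where we stop it. If $\bar\gamma$ is the set of inspected edges, then

$$\langle\sigma_0\rangle_G=\sum_\gamma{\rm wt}(\gamma)\,Q_G(\bar\gamma).$$

A walk ending with a field edge also occurs for free boundary conditions. By the two monotonicity properties, it contributes at least as much there. Only walks ending with a boundary edge remain.

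For such a walk, let $F$ be $\bar\gamma$ without its field edges. Then $Q_G(\bar\gamma)\le Q_G(F)$, and $Q_G(F)$ equals its zero-field value multiplied by

$$\exp\Big(-\int_0^{H'}\Delta_F(s)\,ds\Big),\qquad \Delta_F(s)=\sum_u\big[\langle\sigma_u\rangle_{G,s}-\langle\sigma_u\rangle_{G\setminus F,s}\big].$$

Every summand of $\Delta_F$ is nonnegative. The zero-field contributions of these walks add up to $\langle\sigma_0\rangle^+_{\Lambda_R,0}\le C\xi^{-1/8}$. Since $H\xi^{15/8}=1$, Eq. (9) will follow from

$$\Delta_F(s)\ge c\,\xi^{15/8}(R/\xi-C),\qquad H/2\le s\le H. \tag{11}$$

*Step 2: the magnetization lost along the path.* Consecutive edges in the clockwise inspection share a face. The duals of the edges of $F$ therefore form a connected set $F^*$, which follows $\gamma$ from the origin to the boundary.

Let $\phi$ be the FK measure on $G$ in the field $s$. By FKG, the term of $\Delta_F(s)$ at $u$ is at least

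$$\phi(u\text{ is connected to }g,\text{ but only by paths using }F). \tag{12}$$

Take an integer $r\ge r_0$ of order $\xi$. There are at least $cR/\xi-C$ disjoint boxes $B=z+\Lambda_{50r}$ inside $\Lambda_R$ with centers $z$ on $\gamma$. In each, $F^*$ crosses the annulus $z+(\Lambda_{20r}\setminus\Lambda_{10r})$. It thus crosses one of four $40r\times10r$ rectangles in the short direction.

Choose coordinates, in units of $r$, in which that rectangle is $[0,40]\times[0,10]$. Apply Lemma 2 with

$$S=[-10,50]\times[3,7],\qquad V_1=[-8,-6]\times[4,6],\qquad V_2=[46,48]\times[4,6],$$

and with the further rectangles

$$[-14,42]\times[8,9],\qquad[-14,42]\times[1,2],\qquad[-14,-13]\times[1,9].$$

The three dual crossings and $F^*$ together contain a circuit around $V_1$. This circuit lies in $Y=[-14,42]\times[0,10]$, which is disjoint from $V_2$.

Let $\mathcal C$ be the cluster in (i). Let $\mathcal C'$ be the part inside $Y$ of the cluster of $\omega|_B$ containing $\mathcal C$. Given all other edges, a field edge is open with probability between $\tanh s$ and $1-e^{-2s}$. We have $s|\mathcal C'|\le C$ and $s|\mathcal C\cap V_2|\ge c$. So, with conditional probability at least $c$, no field edge is open at $\mathcal C'$ and some field edge is open at $\mathcal C\cap V_2$.

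Every site of $\mathcal C\cap V_1$ then satisfies the event in Eq. (12), because an open path avoiding $F$ cannot cross the circuit. Each box therefore contributes at least $c\xi^{15/8}$ to $\Delta_F(s)$. This proves Eq. (11).

*Step 3: the torus.* Take $R=\lfloor L/2\rfloor-1$. The torus magnetization per site $m_L$ and the bulk value $m$ both lie between the two expectations in Eq. (9). Also, $\ln Z_L-L^2f\to0$ as the field tends to infinity. The left side of Eq. (10) is thus at most $L^2\int_H^\infty|m_L-m|\,ds$. We split this integral into three ranges.

- For $H\le s\le1$, apply Eq. (9) with the length $s^{-8/15}$. The contribution is at most $C\int_{L/\xi}^\infty Ke^{-cK}dK$.
- For $1\le s\le H_1$, where $H_1$ is a large constant, apply Eq. (9) with $H=1$. The contribution is at most $CL^2e^{-cL}$.
- For $s\ge H_1$, a spin is minus with conditional probability at most $e^{8\beta-2s}$. Disagreement percolation [26] gives $|m_L-m|\le C(3e^{8\beta-2s})^R$.

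Each contribution is $O(e^{-cL/\xi})$. ∎

### D. Dependence on temperature

**Lemma 3.** *For $L\ge8\xi$ and $j\ge3$,*

$$|\partial_\beta^j\ln Z_L(\beta,H)|\le C_j\,\xi^j(L/\xi)^{2j}.$$

*Proof.* The derivative is the sum, over all $j$-tuples of edges, of the joint cumulant $\kappa$ of $E_{e_1},\dots,E_{e_j}$. Define $d(e,e')$ as one plus the sup-distance between the lower-left endpoints of the two edges, truncated at $\xi$. Put $d_i=\min_{l\ne i}d(e_i,e_l)$.

If $d_i\ge100$, let $Y_i$ be the conditional mean of $E_{e_i}-\bar E$ given the spins outside the box of radius $d_i/10$ around $e_i$. Otherwise let $Y_i=E_{e_i}-\bar E$. The boxes are disjoint and nonadjacent, and each meets only its own edge. By the Markov property, $\kappa$ is also the joint cumulant of $Y_1,\dots,Y_j$. Lemma 1(c) gives $|Y_i|\le C/d_i$, so $|\kappa|\le C_j\prod_id_i^{-1}$.

Take the minimal spanning tree of $\{1,\dots,j\}$ for the lengths $d$, breaking ties by a fixed order. Each index chooses its shortest link, which belongs to the tree. Call a link chosen by both of its ends a *pair*. Distinct pairs are disjoint.

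For a pair $\pi$ of length $d_\pi$, let $D_\pi\ge d_\pi$ be the length of the shortest link leaving $\pi$. This exit link belongs to the tree and is not a pair. We claim that

$$|\kappa|\le C_j\,(d_\pi/D_\pi)^\theta\prod_id_i^{-1}. \tag{13}$$

We may assume $D_\pi\ge100d_\pi$. The two variables of the pair then depend only on spins within distance $3d_\pi$ of one of its edges. All the other $Y_i$ depend only on spins farther than $D_\pi/2$ from that edge. By Lemma 1(b), the joint law of the two groups is within $C(d_\pi/D_\pi)^\theta$ of the product law. Under the product law the cumulant vanishes, since $j\ge3$. This proves Eq. (13).

There are at most $j$ pairs, so Eq. (13) implies the same bound with the factor $\prod_\pi(d_\pi/D_\pi)^{\theta'}$, where $\theta'=\theta/j$. In this bound, the inverse length of a pair has exponent $2-\theta'$. Any other tree link is chosen at most once and is the exit link of at most two pairs. Its exponent is at most $1+2\theta'\le2-\theta'$. The exponents add up to $j$. Hence

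$$|\kappa|\le C_j\,\xi^{-j}\sum_{\text{trees}}\ \prod_{\text{links }il}\Big(\frac{\xi}{d(e_i,e_l)}\Big)^{2-\theta'}.$$

Since $\sum_{e'}(\xi/d(e,e'))^{2-\theta'}\le C_jL^2$, summing over the leaves one at a time gives $C_j\xi^{-j}L^{2j}$. ∎

**Proposition 2.** *There is a function $\Psi\in C^\infty(\mathbb R)$ such that, for every real $\eta$,*

$$\lim_{\xi\to\infty}\xi^2\big[f(\beta_c+\eta/\xi,\xi^{-15/8})-f(\beta_c+\eta/\xi,0)\big]=\Psi(\eta)+\frac4\pi\eta^2\ln|\eta|. \tag{14}$$

*Moreover, $\Psi'(0)>0$.*

*Proof. Existence of the limit for $\eta\ne0$.* Write $G=f(\beta,H)-f(\beta,0)$. In the zero-field plus state on $\mathbb Z^2$, put

$$G_n=|\Lambda_n|^{-1}\ln\langle e^{HM_{\Lambda_n}}\rangle^+,\qquad n=\lfloor K\xi\rfloor.$$

Then $G-G_n$ is the integral over $s\in[0,H]$ of the average difference between $m(\beta,s)$ and the magnetization when the field $s$ acts only on $\Lambda_n$. This difference is nonnegative, and Lemma 1(a) bounds it by $C\xi^{-1/8}$.

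Fix $0<\alpha<1$ and let $s\ge\alpha H$. At a site $u$ with $u+\Lambda_R\subset\Lambda_n$, both magnetizations lie between the free and plus values for that box. Equation (9), with a larger $A$, then bounds the average difference by $C_\alpha\xi^{-1/8}/K$. Therefore

$$0\le\xi^2(G-G_n)\le C\alpha+C_\alpha/K.$$

Replacing $e^{HM}$ by $\cosh HM$ changes $\xi^2G_n$ by $O(K^{-2})$. At fixed $K$, the quantity $\langle\cosh HM_{\Lambda_n}\rangle^+$ converges as $\xi\to\infty$, by (I4) and dominated convergence. Indeed, Newman's Gaussian inequality [27] bounds each even correlation by a sum over pairings of two-point functions. These are at most $C_K(1+|u-v|)^{-1/4}$, which dominates both the individual moments and their series. Letting $K\to\infty$ and then $\alpha\to0$ shows that $\xi^2G$ converges.

*Smoothness.* Let $\xi\ge4A$. For $i\ge3$ and $L_i=\lceil2^i\xi\rceil$, define on $[-A,A]$

$$g_i(\eta)=\xi^2L_i^{-2}\ln Z_{L_i}(\beta_c+\eta/\xi,H).$$

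Proposition 1 gives $\|g_{i+1}-g_i\|\le C\exp(-c2^i)$. Lemma 3 gives $\|g_i^{(j)}\|\le C_j2^{2ij}$ for $j\ge3$. By Eq. (7), the derivatives of $g_{i+1}-g_i$ of each fixed order $j\ge3$ are summable in $i$, uniformly in $\xi$. Consequently

$$\Psi_\xi(\eta)=\xi^2\big[f(\beta_c+\eta/\xi,H)-f_c-\sqrt2\,\eta/\xi\big]-\eta^2\Big(\frac4\pi\ln\xi+f_2\Big)$$

is smooth, and each of its derivatives of order at least three is bounded uniformly in $\xi$.

Equation (5) gives $\xi^2G=\Psi_\xi(\eta)+\frac4\pi\eta^2\ln|\eta|+o(1)$. So $\Psi_\xi$ converges at every $\eta\neq0$. Its values at three such points, together with the bound on the third derivative, also bound the derivatives of lower order. By Arzelà–Ascoli, $\Psi_\xi$ converges with all its derivatives on $[-A,A]$. Since $A$ is arbitrary, Eq. (14) follows.

*The sign.* Griffiths' inequality makes $\langle\cosh HM\rangle$ increasing in $\beta$, so the right side of Eq. (14) is nondecreasing. Thus

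$$\Psi'(0)\eta+\frac4\pi\eta^2\ln\eta+O(\eta^2)\ge0$$

for small $\eta>0$. This forces $\Psi'(0)>0$. ∎

## III. The tail regime in the critical window

### A. A formula for finite lattices

Let $P_{L,\beta}$ denote the zero-field Ising measure on the torus.

**Proposition 3.** *Assume Eq. (4), and let $K=L/\xi$ be sufficiently large. Then $L^2\chi(\beta,H)$ is of order $K^2/H^2$. If $k=L^2m(\beta,H)$ is a possible value of $M$, then*

$$P_{L,\beta}(M=k)=\frac{2+O(K^{-2})}{\sqrt{2\pi L^2\chi(\beta,H)}}\exp\Big\{L^2[f(\beta,H)-f(\beta,0)]-Hk-U_L(\beta)\Big\}. \tag{15}$$

*Proof. Cumulants.* By the Lee–Yang theorem, $\ln Z_L(\beta,z)$ is analytic for $\operatorname{Re}z>0$. On the disc $|z-H|\le3H/4$, its real part is at most $\ln Z_L(\beta,2H)$. Lemma 1(a) and translation invariance give

$$\ln Z_L(\beta,2H)-\ln Z_L(\beta,H)\le CL^2H\xi^{-1/8}=CK^2.$$

The Borel–Carathéodory and Cauchy inequalities now yield

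$$|\partial_z^j\ln Z_L(\beta,z)|\le C_jK^2H^{-j},\qquad|z-H|\le H/4,\quad j\ge1. \tag{16}$$

Dividing by the volume and taking the limit gives the same bounds for $L^2f$. Apply Eqs. (7) and (10) to $\ln Z_L-L^2f$ on $[H,5H/4]$. In the field $H$, it follows that $M$ has

$$\text{mean }L^2m+O(e^{-cK}/H),\qquad\text{variance }L^2\chi+O(e^{-cK}/H^2).$$

*The characteristic function.* Put $\varphi(u)=\langle e^{iuM}\rangle_{\beta,H}$ for $0<u\le\pi/2$. Given $\omega$, the clusters have independent signs with means $\tanh(H|\mathcal C|)$. Hence

$$|\varphi(u)|\le\phi\Big(\prod_{\mathcal C}\Big[1-\frac{\sin^2(u|\mathcal C|)}{\cosh^2(H|\mathcal C|)}\Big]^{1/2}\Big).$$

Let $\nu=\max(u,H)$, and choose $r$ to be a small constant times $\nu^{-8/15}$. The torus contains of order $L^2\nu^{16/15}$ disjoint boxes of size of order $r$. Apply Lemma 2 in each, with four further rectangles whose dual crossings surround $S$. Conditionally on its exterior, each box contains, with probability at least $c$, an entire cluster with $c/\nu\le|\mathcal C|\le1/\nu$. If $r$ is below $r_0$, use isolated sites instead; these also occur with conditional probability at least $c$.

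Each such cluster contributes a factor at most $\exp(-cu^2/\nu^2)$. Their number dominates a binomial variable, so

$$|\varphi(u)|\le\exp\Big(-cK^2\min\{(u/H)^2,(u/H)^{16/15}\}\Big). \tag{17}$$

Letting $u\to0$ shows that the variance is at least $cK^2/H^2$. With Eq. (16), this proves the assertion about $\chi$.

*Inversion.* In the field $H$, the probability that $M=k$ is

$$\frac1\pi\int_{-\pi/2}^{\pi/2}\varphi(u)e^{-iku}\,du.$$

Substitute $u=sH/K$. By Eq. (17), the range $|s|>K^{1/4}$ contributes a relative error $O(e^{-c\sqrt K})$. In the remaining range, Eq. (16) shows that the integrand is the Gaussian with the variance of $M$, multiplied by

$$1+i\kappa' s^3/K+O\big((1+s^6)/K^2\big),$$

where $\kappa'$ is real and bounded. The odd term integrates to zero. The probability is therefore $(2+O(K^{-2}))/\sqrt{2\pi L^2\chi}$.

To return to zero field, multiply by $e^{-Hk}Z_L(\beta,H)/Z_L(\beta,0)$ and use Eq. (10). ∎

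### B. The tail formula

Define the scaled PDF by

$$p_{L,t}(x)=\tfrac12L^{15/8}\,P_{L,\beta_c+t/L}(M=k),$$

where $k$ is a possible value of $M$ nearest to $xL^{15/8}$. By (I2), the scaled coexistence curve is $t/x^8=y^*$, where $y^*=1/(8\sqrt2)$. We interpret $|t|^{4t^2/\pi}$ as $1$ at $t=0$.

**Theorem.** *There are smooth functions $\Gamma$ and $\Pi>0$ on $(-\infty,y^*)$ with the following property. For every compact $J\subset(-\infty,y^*)$ there are $x_0$ and $C$ such that, whenever $x\ge x_0$ and $y=t/x^8\in J$,*

$$\limsup_{L\to\infty}\Big|\frac{p_{L,t}(x)}{\mathcal P_t(x)}-1\Big|\le Cx^{-16}, \tag{18}$$

*where*

$$\mathcal P_t(x)=\Pi(y)\,|t|^{4t^2/\pi}e^{-U(t)}\,x^{7-32t^2/\pi}\,e^{-x^{16}\Gamma(y)}. \tag{19}$$

*In particular, for every fixed real $t$, as $x\to\infty$,*

$$\mathcal P_t(x)=p_\infty(t)\,x^{7-32t^2/\pi}\exp(-a_\infty x^{16}+b_\infty tx^8)\,\big[1+O(x^{-8})\big], \tag{20}$$

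$$p_\infty(t)=\sqrt{\frac{120a_\infty}{\pi}}\;|t|^{4t^2/\pi}\,e^{-U(t)-c_\infty t^2}. \tag{21}$$

*The constants do not depend on $t$. They are*

$$a_\infty=\frac1{16}\Big(\frac{15}{16\Psi(0)}\Big)^{15}>0,\qquad b_\infty=(16a_\infty)^{8/15}\Psi'(0)>0,$$

$$c_\infty=\frac{2b_\infty^2}{15a_\infty}-\frac{\Psi''(0)}2+\frac{32}{15\pi}\ln(16a_\infty).$$

*Proof.* For $h>0$, put

$$W_L(t,h)=L^2\big[f(\beta_c+t/L,hL^{-15/8})-f(\beta_c+t/L,0)\big].$$

Here $\xi=Lh^{-8/15}$ and $\eta=th^{-8/15}$. Proposition 2 gives

$$W_L(t,h)\to w(t,h)+\frac4\pi t^2\ln|t|,\qquad w(t,h)=h^{16/15}\Psi(th^{-8/15})-\frac{32}{15\pi}t^2\ln h. \tag{22}$$

The bounds (16) for $f$ show that the $h$-derivatives also converge, locally uniformly. The lower bound on $\chi$ in Proposition 3, which is a bulk quantity, gives $w_{hh}>0$ everywhere. At $t=0$ this implies $\Psi(0)>0$.

The function $w$ is smooth and satisfies

$$w(x^8y,x^{15}v)=x^{16}w(y,v)-\frac{32}{\pi}(x^8y)^2\ln x. \tag{23}$$

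We next solve the equation $w_h(y,v)=1$. Its left side is strictly increasing in $v$ and tends to infinity. For $y\ne0$, concavity of $m$ in the field (GHS) and (I2) give

$$w_h(y,v)\le\big(8\sqrt2\max(y,0)\big)^{1/8}+Cv|y|^{-7/4}.$$

For $y=0$, we have $w_h=\frac{16}{15}\Psi(0)v^{1/15}$. So for each $y<y^*$ there is a unique solution $v(y)>0$. It is smooth, by the implicit function theorem. Define

$$\Gamma(y)=v(y)-w(y,v(y)),\qquad\Pi(y)=\big[2\pi w_{hh}(y,v(y))\big]^{-1/2}.$$

Now fix $x$ and $t=x^8y$ with $y\in J$. By Eq. (23), the equation $w_h(t,h)=x$ is solved by $h=x^{15}v(y)$. For large $L$, the equation $\partial_hW_L(t,h_L)=k/L^{15/8}$ has a solution $h_L$, and $h_L\to h$.

Apply Proposition 3 with $H=h_LL^{-15/8}$. In the limit, $\tau\xi\to y\,v(y)^{-8/15}$, which is bounded on $J$. Also $K\to x^8v(y)^{8/15}$, which is of order $x^8$. Using (I3), every limit point of $p_{L,t}(x)$ equals

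$$\frac{1+O(x^{-16})}{\sqrt{2\pi w_{hh}(t,h)}}\,\exp\Big\{w(t,h)-hx+\frac4\pi t^2\ln|t|-U(t)\Big\},$$

with an error constant depending only on $J$. Equation (23) gives

$$w_{hh}(t,h)=x^{-14}w_{hh}(y,v(y)),\qquad w(t,h)-hx=-x^{16}\Gamma(y)-\frac{32}{\pi}t^2\ln x.$$

This proves Eqs. (18) and (19).

It remains to expand at $y=0$. There, $v_0=v(0)=[15/(16\Psi(0))]^{15}$ and $w_{hh}(0,v_0)=1/(15v_0)$. Differentiating the definition of $\Gamma$ gives

$$\Gamma(0)=\frac{v_0}{16}=a_\infty,\qquad\Gamma'(0)=-w_t=-b_\infty,\qquad\Gamma''(0)=-w_{tt}+\frac{w_{th}^2}{w_{hh}}=2c_\infty,$$

with the derivatives evaluated at $(0,v_0)$. Also $\Pi(0)=(120a_\infty/\pi)^{1/2}$. Taylor expansion at $y=t/x^8$ yields Eqs. (20) and (21). ∎

The theorem does not assume that the law of $M/L^{15/8}$ converges. The proof allows $x$ to be replaced by any sequence $x_L\to x$, so the estimate holds for the tail density of every subsequential limit law.

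### C. The prefactor and the Privman–Fisher coefficient

The exponent of the prefactor is

$$\psi(t)=7-\frac{32}{\pi}t^2.$$

It is the same on both sides of the transition, is largest at the critical point, and is negative for $|t|>\sqrt{7\pi/32}\approx0.83$. Rescaling $x$ by a constant, as in the root-mean-square normalization of Ref. [5], does not affect it.

Let $U_o(t)=-U(t)$ be the Privman–Fisher coefficient at scaled temperature $t$. Equation (21) is equivalent to

$$U_o(t)=\frac12\ln\frac{2\pi p_\infty(t)^2}{a_\infty\delta(\delta+1)}-\frac4\pi t^2\ln|t|+c_\infty t^2. \tag{24}$$

At $t=0$, Eqs. (20) and (24) reduce to the conjectures (1) and (2). For other $t$, Eq. (6) determines the amplitude explicitly in terms of the two bulk constants $a_\infty$ and $c_\infty$.

As a consistency check, one may insert the field-theoretical value $m(\beta_c,H)\simeq1.058986\,H^{1/15}$ quoted in Ref. [6], which we do not prove. It gives $a_\infty\approx0.0265$ and $p_\infty(0)\approx0.530$. The broad-histogram fits of Ref. [5], in the same normalization, are $0.0268(5)$ and $0.556(21)$.

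## IV. Conclusions

We have obtained the tail of the order-parameter PDF of the square Ising model on the torus, including its prefactor and amplitude, at every temperature in the critical window. The usual ansatz holds only at $t=0$. Elsewhere, the exponential acquires the term $b_\infty tx^8$, and the specific-heat logarithm lowers the prefactor exponent by exactly $32t^2/\pi$. Equation (19) covers the joint limit of large $x$ and $|t|$ outside the coexistence curve, while Eq. (15) applies directly to finite lattices.

We have not evaluated $\Psi(0)$, $\Psi'(0)$ or $\Psi''(0)$ in closed form. The region inside the coexistence curve, where droplets are expected to govern the distribution, is not covered by our method.
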